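# S-duality of the superconformal index and elliptic genera of dual abelian fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the full superconformal index of $\mathcal N=4$ Yang–Mills theory is invariant under Langlands duality, for every gauge algebra and all values of the fugacities. This settles the conjectured transformation between elliptic hypergeometric integrals of types $B_n$ and $C_n$. We deduce it from a general T-duality theorem: smooth relatively Calabi–Yau varieties fibred in dual abelian varieties have the same elliptic class on the base, whatever their singular fibres.

## 1. Introduction

Raghavendran and Yoo [RY] seek mathematical forms of S-duality for twisted $\mathcal N=4$ gauge theory and relate it to the duality of Hitchin systems. The twist that retains the most information is the holomorphic one, with fields $\Omega^{0,\bullet}(\mathbb C^2)[\epsilon_1,\epsilon_2,\epsilon_3]\otimes\mathfrak g$. The graded Euler characteristic of its local operators is the superconformal index [KMMR]. For a root system $R$ of rank $n$ with Weyl group $W$, it is

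$$I_R=\frac{\big((p;p)_\infty(q;q)_\infty\prod_k\Gamma_e(s_k)\big)^n}{|W|}\int\prod_{\alpha\in R}\frac{\Gamma_e(s_1x^\alpha)\Gamma_e(s_2x^\alpha)\Gamma_e(s_3x^\alpha)}{\Gamma_e(x^\alpha)}\,dx .$$

Here $dx$ is Haar probability measure on the compact torus, the parameters lie in the punctured unit disc, $s_1s_2s_3=pq$, and
$$\Gamma_e(x)=\prod_{i,j\ge0}\frac{1-p^{i+1}q^{j+1}/x}{1-p^iq^jx}.$$

S-duality predicts $I_R=I_{R^\vee}$. Outside types $B_n$ and $C_n$ this is a change of variables. The identity $I_{B_n}=I_{C_n}$ was conjectured by Gadde, Pomoni, Rastelli and Razamat [GPRR, Appendix A].

**Previous results.** Spiridonov and Vartanov [SV] treated $n\le2$ and several degenerations, including $p=s_2=0$. The strongest result known to me is due to Huang, Ren and Wang [HRW]. They proved the flavored Schur specialization $s_3=p$, which retains two of the four parameters, for all $n$. Chang and Lin [CL] showed that the underlying classical cohomologies for $B_3$ and $C_3$ are not isomorphic.

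**Theorem A.** *For every reduced root system $R$ and all $p,q,s_1,s_2,s_3$ as above, $I_R=I_{R^\vee}$. In particular $I_{B_n}=I_{C_n}$ for all $n$.*

Put $\mathbf e(x)=e^{2\pi ix}$. Let $\theta$ be the odd Jacobi theta function of modulus $\tau$, and set
$$\phi(x,z)=\frac{\theta'(0)\,\theta(x-z)}{\theta(x)\,\theta(-z)} .$$
The elliptic class of a smooth variety with Chern roots $x_i$ is $\mathcal{E}ll(X)=\prod x_i\phi(x_i,z)$.

**Theorem B.** *Let $\pi:X\to B$ and $\pi':X'\to B$ be projective morphisms of smooth connected quasi-projective complex varieties. Suppose that $K_X$ and $K_{X'}$ are $\mathbb Q$-linearly equivalent to pullbacks from $B$, and that the generic fibres are dual abelian varieties. Then $\pi_*\mathcal Ell(X)=\pi'_*\mathcal Ell(X')$ in $H^*(B,\mathbb C)$.*

For Hodge numbers, results of this kind are due to Groechenig, Wyss and Ziegler [GWZ]. Hodge numbers do not in general determine the elliptic genus.

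**Method.** Sections 2–4 prove Theorem B. We write the elliptic class as a Gaussian integral over affine 2-tori in the smooth part of the fibration, using a Berline–Vergne type deformation. We then apply Poisson summation, as in the physicists' derivation of T-duality. Sections 5–6 identify specializations of $I_R$ with equivariant elliptic genera of Hitchin systems. The device of expanding in $p$ and specializing to a Zariski dense set is borrowed from Rains [Ra].

## 2. Reduction to toroidal models

### 2.1. Orbifold elliptic classes

In Sections 2–4, a pair $(\lambda_1,\lambda_2)$ of real numbers, vectors or vector fields is combined into $\lambda=\lambda_1-\tau\lambda_2$. For $\chi\in(\mathbb Q/\mathbb Z)^2$ represented by $(\lambda_1,\lambda_2)$, put
$$\phi_\chi(x,z)=\mathbf e(\lambda_2z)\,\phi(x+\lambda,z).$$
Put $\psi_\chi=\phi_\chi$ for $\chi\ne0$, and $\psi_0=x\phi$. For real $z\notin\mathbb Z$ we have Kronecker's formula

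$$\phi_\chi(x,z)=\lim_{\epsilon\to0^+}\sum_{(\lambda_1,\lambda_2)\in\chi}\mathbf e(\lambda_2z)\,\frac{e^{-\epsilon\bar\lambda(x+\lambda)}}{x+\lambda}.\tag{1}$$

Indeed, two summations by parts in $\lambda_2$ make the series absolutely convergent, uniformly in $\epsilon$. The limit has the same poles, residues and nontrivial multipliers as $\phi_\chi$.

Let a finite group $\Gamma$ act effectively on a smooth projective variety $Y$. Let $E=\sum E_i$ be an invariant simple normal crossing (snc) divisor. Assume it is *strict*: each translate of $E_i$ is equal to or disjoint from $E_i$. Let $\Delta=\sum(1-a_i)E_i$ be invariant, with $a_i\in\mathbb Q_{>0}$. Define

$$\mathcal Ell(Y,\Delta,\Gamma)=\frac1{|\Gamma|}\sum_{g}\sum_{Z}\iota_{Z*}\Big(\mathcal E_g\big(T_Y(-\log E)\big)\prod_i\psi_{\chi_i}(E_i,a_iz)\Big).\tag{2}$$

Here $g=(g_1,g_2)$ runs over commuting pairs and $Z$ over components of $Y^g$. The character of $g$ on $\mathcal O(E_i)|_Z$ is $\chi_i$, which is zero unless $Z\subset E_i$. The class $\mathcal E_g(F)$ is the product of $\psi_\chi(x,z)$ over the Chern roots $x$ of the $\chi$-eigenbundles of $F$.

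Up to normalization, (2) is [BL, Definition 3.2] written with the logarithmic tangent bundle. The McKay correspondence [BL, Theorem 5.3] says that its pushforward to $Y/\Gamma$ equals that of $\mathcal Ell(Y_1,\Delta_1,1)$, for any log resolution $Y_1$ of the quotient pair with crepant pullback $\Delta_1$.

### 2.2. Volume forms

In the setting of Theorem B, fix a polarization, viewed as an isogeny from the generic fibre of $X$ to that of $X'$. Choose a rational top form $\omega'$ on $X'$ with no zero or pole on the generic fibre, and let $\omega$ be its pullback. By hypothesis, $\operatorname{div}\omega=\pi^*H$ and $\operatorname{div}\omega'=\pi'^*H'$ for $\mathbb Q$-divisors $H,H'$.

Over the generic point of a prime divisor of $B$, the smooth locus of $\pi$ is a weak Néron model. So the coefficient of $H$ is the order of $\omega$ on the Néron model [BLR, §4.3]. In characteristic zero, isogenies are étale on Néron models. Hence $H=H'$.

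Choose smooth projective compactifications $\bar X,\bar X'\to\bar B$ with snc boundaries. Let $\bar H$ be the closure of $H$ minus a large multiple of $\bar B\setminus B$. Then $\Delta=\pi^*\bar H-\operatorname{div}\omega$ is supported off $X$ and has nonpositive coefficients. Define $\Delta'$ likewise. It suffices to show that the elliptic classes of $(\bar X,\Delta)$ and $(\bar X',\Delta')$ have the same pushforward to $\bar B$.

### 2.3. Mumford models

Let $d$ be the fibre dimension. We use the projective toroidal compactifications of the universal principally polarized abelian scheme with level structure ([FC, Ch. VI], [P]). They yield the following data:

- a finite Galois étale cover $S^\circ$ of a dense open subset of $B$, with group $\Gamma$, over which $X,X'$ become dual abelian schemes $A,A'$;
- smooth projective $\Gamma$-equivariant compactifications $\bar A,\bar A'\to S\to\bar B$ with strict snc boundaries.

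Write $D=\sum D_j$ and $E=\sum E_i$ for the boundaries of $S$ and $\bar A$. Let $\Lambda$ be the local system of first homology groups of $A$, and $V=\Lambda\otimes\mathbb R$. Then $S$ is covered by finitely many polydiscs on which the following holds, and likewise for $A'$.

**(M1)** We have $D=\{x_1\cdots x_\ell=0\}$. Each element of $\Gamma$ either moves the polydisc off itself, or multiplies $x_1,\dots,x_\ell$ by roots of unity and fixes the other coordinates.

**(M2)** Write $x_j=\mathbf e(\zeta_j)$. There are rational flat coordinates $u=(u',u'')\in\mathbb R^d\times\mathbb R^d$ on $V$ for which $u'+\Omega u''$ is a holomorphic fibre coordinate, where
$$\Omega=\sum\zeta_jb_j+\Omega_0(x),\qquad \operatorname{Im}\Omega\ge c\Big(1+\sum(\operatorname{Im}\zeta_j)b_j\Big),\quad c>0.$$
These matrices are symmetric, the $b_j$ are rational and positive semidefinite, and $\Omega_0$ is holomorphic across $D$.

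**(M3)** Put $\Lambda_0=\Lambda\cap\{u''=0\}$ and $b_v=\sum v_jb_j$. Then $\bar A$ is the quotient by $\Lambda/\Lambda_0$ of the toric partial compactification defined by a regular fan in $\mathbb Z^\ell\oplus\Lambda_0$. The fan is invariant, has finitely many orbits of cones, and has support $\{(v,b_vy):v\ge0,\ y\in\mathbb R^d\}$.

To obtain these data, choose $S^\circ$ so that $A\to A'$ can be followed by an isogeny onto a compatibly principally polarized scheme with level-3 structure. Shrink the open set and blow up $\bar B$ until its complement is snc and the normalization in $S^\circ$ maps to the compactified moduli space. By Abhyankar's lemma, an equivariant toric resolution $S$ satisfies (M1).

Now pull back the universal compactification, normalize it in $A$, and take the normalized graph of its $\Gamma$-conjugates. Finish with an equivariant projective regular subdivision and a barycentric subdivision. After the pullback, each operation only changes the lattice or subdivides the fan.

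By Cramer's rule and Cauchy–Binet, each cone lies in a set $\{(v,b_vy):|y|\le C\}$. By periodicity, each such set is therefore covered by finitely many cones.

### 2.4. What has to be proved

By (M3), $T_{\bar A}(-\log E)$ is an extension of the pullback of $T_S(-\log D)$ by the pullback of a bundle $\mathfrak l$ extending $\operatorname{Lie}A$. The polarization identifies $\mathfrak l$ with its analogue for $A'$.

Let $\sum(1-a_i)E_i$ be the crepant pullback of $\Delta$, so $a_i>0$. The form $\omega$ is a rational section of $K_S(D)\otimes\det\mathfrak l^*$. Hence $\sum a_iE_i$ is the pullback of a divisor $\sum\mathbf a_jD_j$, and by §2.2 the same $\mathbf a$ occurs for $A'$.

Apply the McKay correspondence and pair (2) with a class on $\bar B$. This reduces Theorem B to showing, for each commuting pair $g$ and each $\beta\in H^*(S^g)$, that

$$\Theta(A)=\sum_{Z\subset\bar A^g}\int_Z\beta\prod_i\psi_{\chi_i}(E_i,a_iz)\quad\text{equals}\quad\Theta(A').\tag{3}$$

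Fix $g$, and represent $\beta$ by a closed form on a neighbourhood of $S^g$. Both sides are meromorphic in $z$, so we take $z$ real and irrational.

## 3. A semi-flat formula

### 3.1. Conventions

Choose $\Gamma$-compatible hermitian metrics on the bundles $\mathcal O(D_j)$ and $\mathcal O(E_i)$. Let $r_j,\rho_i\ge0$ be $-\frac1{2\pi}\log$ of the norms of the canonical sections. Let $\vartheta^S_j,\vartheta_i$ be the angular 1-forms, of period 1. Thus $e_i=-d\vartheta_i$ is a smooth form representing $E_i$.

Let $L\to\infty$. We use two auxiliary functions:

- a cutoff $\kappa=\prod_j\kappa_0(r_j/L^3)$, where $\kappa_0=1$ on $[0,1]$ and $\kappa_0=0$ on $[2,\infty)$;
- a smooth nonincreasing function $f$, equal to $L$ on $[0,L]$ and to $1/L$ on $[2L,\infty)$, obtained by rescaling a fixed step function.

We work on the support of $\kappa$. In a chart we use the coordinates $\zeta_j$, the remaining $x_j$, and $u$, with $\operatorname{Re}\zeta$ and $u$ in a bounded fundamental domain.

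A tensor is *moderate* if each of its derivatives is $O(L^C)$ for some $C$. It is *negligible* if each is $O(L^{-C})$ for all $C$. The sign $\approx$ denotes equality up to a negligible error. For example, $x_j\approx0$ where $r_j\ge L$. Bounds may also depend polynomially on the parameters $(v,\nu)$ below, since such factors are always summed against Gaussians of moderate width.

Let $G$ be any fixed positive multiple of the Hodge metric
$$(u'+\bar\Omega u'')^T(\operatorname{Im}\Omega)^{-1}(u'+\Omega u'').$$
With $du$ the flat vertical projection, define the moderate tensor
$$Q_0=\sum_jf(r_j)(\vartheta^S_j)^2+G(du,du).$$

The logarithms of the local monodromies are $N_j(u',u'')=(-b_ju'',0)$. They satisfy $N_jN_{j'}=0$. Put $N_v=\sum v_jN_j$. For $v\in\mathbb R^\ell$ and $\nu\in V$, consider on the universal cover the vector field
$$\xi(v,\nu)=\sum_jv_j\frac{\partial}{\partial\operatorname{Re}\zeta_j}+(N_vu+\nu)\frac{\partial}{\partial u}.$$
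Two such fields commute if $N_v\tilde\nu=N_{\tilde v}\nu$.

We use $\xi(v,\nu)$ only where $r_j\ge L$ for all $j$ with $v_j\neq0$. There its horizontal part is independent of the chart up to a negligible error, and we patch these parts by a partition of unity on $S$. Its contraction with any smooth form on $S$ is negligible. From (M2),

$$\mathcal L_{\xi(v,\nu)}Q_0\approx0,\qquad Q_0(\xi(v,\nu))\ge L^{-C}|(v,\nu)|^2,\qquad G(P,P)\ge c\,r_j|N_jP|^2 .\tag{4}$$

Where $\rho_i>L^2$, let $(v^i,n^i)$ generate the ray of the nearby lift of $E_i$, and put $\partial_i=\xi(v^i,n^i)$. Its time-one flow is the deck transformation of a small loop around $E_i$. Up to a negligible error it is the toric rotation about $E_i$, so $\vartheta_{i'}(\partial_i)\approx\delta_{ii'}$. Its vertical part is a bounded vector in the image of $b_{v^i}$. Hence (M2) gives

$$Q_0(\partial_i)\le C/L.\tag{5}$$

Note also that $a_i=\mathbf a\cdot v^i$.

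### 3.2. Sectors

Let $v=(v_1,v_2)$ be a pair of rational vectors indexed by the $D_j$. Let $S_v\subset S^\circ$ be the open set where $r_j>L$ for all $j$ in the support of $v$, and where $g_k$ is, in a chart, the rotation $x_j\mapsto\mathbf e(v_{kj})x_j$.

Over $S_v$, the lifts of $g_k$ that translate $\zeta$ by $v_k$ have the form
$$\tilde g_k(\zeta,u)=(\zeta+v_k,\ \gamma_ku+n_k),\qquad n_k\in\Lambda .$$
Here $\gamma_k=\sigma_k(1+N_{v_k})\in\operatorname{Aut}\Lambda$. The $\sigma_k$ have finite order and commute with each other and with all $N_j$. Write $V=V_1\oplus V_2$, where $V_1$ is their common fixed space and $V_2$ its invariant complement.

A *sector* is a point $(\zeta,u)$ over $S_v$ together with commuting lifts $\tilde g_1,\tilde g_2$ such that
$$\delta_k:=(\gamma_k-1)u+n_k\in V_1\qquad(k=1,2).$$
Sectors are taken modulo deck transformations. They form a manifold $\mathcal I=\bigsqcup_v\mathcal I_v$ immersed in $A$. On a local sheet, the $V_2$-component of $u$ is constant with bounded denominator, and the $V_1$-component is free. We orient $V_1$ by the polarization. Put
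$$P_k=(1-\tfrac12N_{v_k})\delta_k,\qquad \nu_k=P_k-N_{v_k}u,\qquad \xi_k=\xi(v_k,\nu_k).$$

The pairs $(v_k,\nu_k)$ are locally constant on $\mathcal I$ and lie in a fixed lattice. The fields $\xi_1,\xi_2$ are tangent to $\mathcal I$, and they commute because the lifts do. The time-one flow of $\xi_k$ takes the point to its image under $\tilde g_k$. Thus a sector is an affine 2-torus in $A/\Gamma$.

Put $\xi=\xi_1-\tau\xi_2$ and $d_\xi=d-\iota_\xi$. For a positive semidefinite tensor $Q$ on $A$, define
$$J(Q)=\int_{\mathcal I}\mathbf e(z\,\mathbf a\cdot v_2)\;\kappa\,\beta\;e^{d_\xi\eta},\qquad\eta=Q(\bar\xi,\,\cdot\,).$$
The integrand contains the Gaussian $e^{-Q(\bar\xi,\xi)}$.

**Proposition 1.** *$J(Q_0)\to\Theta(A)$ as $L\to\infty$.*

### 3.3. Proof of Proposition 1

**Step 1: tame and toric sectors.** Call a sector *tame* if $N_j\nu_1=N_j\nu_2=0$ whenever $r_j\ge L$. Call it *toric* if $\xi=\sum\lambda_i\partial_i$, where only indices with $\rho_i>L^2$ occur.

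Toric sectors are tame. So is every sector with $Q_0(\bar\xi,\xi)\le\sqrt L$. This follows from (4), because $N_jP_k=N_j\nu_k$ lies in a fixed lattice.

In a chart, let $\varphi_i$ be linear on each cone, equal to 1 on the ray generators belonging to $E_i$ and to 0 on the others. By (M3),
$$\rho_i=\varphi_i(r,b_ru'')+O(1).$$
On the right, replace each $r_j$ by $\max(r_j-2L,0)$ and mollify in $(r,u'')$ at scale $L^{-3}$. This gives a moderate function $\tilde\rho_i=\rho_i+O(L)$. It satisfies $\xi_k\tilde\rho_i\approx0$ for every tame sector.

**Step 2: shifting a sector.** Suppose a sector is tame and $\rho_i\ge4L^2$. We claim that for each $m\in\mathbb Z$, replacing $\xi_2$ by $\xi_2+m\partial_i$ gives a sector with the same germ of image in $A$.

By Step 1, the flow line of $\xi_k$ from the point to its $g_k$-translate stays in $\{\rho_i>L^2\}$. So $E_i$ meets $g_kE_i$, and they coincide by strictness. Hence $\tilde g_k$ preserves $\partial_i$. By tameness, $\xi_k$ commutes with $\partial_i$.

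The map $\exp(-\xi_k)\tilde g_k$ is fibrewise affine with linear part $\sigma_k$. It fixes the point and preserves $\partial_i$. So the vertical part of $\partial_i$ lies in $V_1$. The lifts $\tilde g_1$ and $\exp(m\partial_i)\tilde g_2$ therefore define the required sector. Its phase is the old phase times $\mathbf e(ma_iz)$.

**Step 3: deformation invariance.** Let $\mathcal I'$ be $\mathcal I$ or its toric part. Let $Q_s$, $0\le s\le1$, be a linear path of moderate semidefinite tensors such that, on $\mathcal I'$:

1. $Q_s(\bar\xi,\xi)\ge L^{-C}|(v,\nu)|^2$ everywhere, and $Q_s(\bar\xi,\xi)\ge\sqrt L$ on the boundary of $\mathcal I'$;
2. where $Q_s(\bar\xi,\xi)\le\sqrt L$, the sector is tame and $\mathcal L_\xi Q_s\approx0$;
3. $L^{-C}\le Q_s(\partial_i)\le C/L$ where $\rho_i\ge4L^2$.

We show that the integral over $\mathcal I'$ changes negligibly along the path. Since $d_\xi^2=-\mathcal L_\xi$,
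$$\partial_se^{d_\xi\eta}=d_\xi\big(\dot\eta\,e^{d_\xi\eta}\big)-\dot\eta\,(\mathcal L_\xi\eta)\,e^{d_\xi\eta}.$$

All volumes are moderate, so sectors with $Q_s(\bar\xi,\xi)\ge\sqrt L$ contribute negligibly. Elsewhere $\mathcal L_\xi\eta\approx0$, by condition 2 and $[\xi,\bar\xi]=0$. Also $\iota_\xi\beta\approx0$. After applying Stokes' theorem, only the term
$$\int_{\mathcal I'}\mathbf e(z\,\mathbf a\cdot v_2)\;d\kappa\;\beta\,\dot\eta\,e^{d_\xi\eta}$$
remains.

At each point of the support of $d\kappa$, choose $i$ with $\rho_i\ge cL^3$. Group the tame sectors there into the families of Step 2. On one family, the sum of the integrands has the form
$$\sum_{m\in\mathbb Z}\mathbf e(ma_iz)\,\Pi(m)\,e^{-\epsilon(m-m_0)^2},\qquad L^{-C}\le\epsilon\le C/L.$$
Here $m_0$ is real and moderate, and $\Pi$ is a form-valued polynomial of bounded degree with moderate coefficients. Since $a_iz\notin\mathbb Z$, Poisson summation bounds this sum by $O(L^Ce^{-cL})$. So the remaining term is negligible too.

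**Step 4: two deformations.** For a set $I$ of indices with $\rho_i>L^2$, put
$$K_I(w)=\min_{c_i\in\mathbb R}Q_0\Big(w-\sum_{i\in I}c_i\partial_i\Big).$$
This is a moderate tensor, and tame sectors preserve it up to a negligible error. For a non-toric sector, some lattice vector $(v_k,\nu_k)$ lies outside the span of the $(v^i,n^i)$, $i\in I$. Only finitely many such spans occur over the fundamental domain. So (4) gives $K_I(\bar\xi,\xi)\ge L^{-C}$.

Let $\varsigma:\mathbb R\to[0,1]$ be smooth, with $\varsigma=0$ below 2 and $\varsigma=1$ above 3. In each chart put
$$K=\sum_I\ \prod_{i\in I}\varsigma(\tilde\rho_i/L^2)\prod_{i\notin I}\big(1-\varsigma(\tilde\rho_i/L^2)\big)\,K_I,$$
and patch by a partition of unity on $S$. Then:

- $\mathcal L_\xi K\approx0$ on tame sectors;
- $K(\partial_i)\approx0$ where $\rho_i\ge4L^2$;
- $K(\bar\xi,\xi)\ge L^{-C}$ on non-toric sectors.

Put $Q_1=Q_0+L^{C+1}K$. By (4), (5) and Step 3, $J(Q_0)\approx J(Q_1)$. Non-toric sectors contribute negligibly to $J(Q_1)$.

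On the toric part, Step 3 applies again to the segment from $Q_1$ to
$$Q_2=\sum_if_i\,\vartheta_i^2,\qquad f_i=f(\rho_i/L).$$
Indeed, $Q_2(\bar\xi,\cdot)\approx\sum f_i\bar\lambda_i\vartheta_i$, with $f_i=L$ at $\rho_i=L^2$ and $f_i=1/L$ for $\rho_i\ge2L^2$.

**Step 5: evaluation.** At a toric sector, $g_1$ and $g_2$ move the point a negligible distance in $\bar A$. So the point is close to a unique component $Z$ of $\bar A^g$.

Take local coordinates $(w,t,t')$ linearizing $g$. The $w_i$ cut out the $E_i$, the $t$ are invariant, and the $t'$ carry nontrivial characters. Comparing the arguments of the $w_i$ shows that $\lambda_i$ represents $\chi_i$ for every $i$.

Conversely, fix $Z$ and representatives $\lambda_i$ of the $\chi_i$, and put $I=\{i:\lambda_i\ne0\}$. Consider the region near $Z$ where $\rho_i>L^2$ for all $i\in I$. There the maps $\exp(-\xi_k)g_k$ generate a finite group. As in Step 2, its fixed locus is exactly the set of toric sectors with these $\lambda_i$. The action is negligibly close to the linear action on $t'$ alone. Averaging the coordinates over the group shows that the fixed locus is a graph $t'\approx0$ over the variables $(w,t)$.

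On this graph,
$$e^{d_\xi\eta}\approx\prod_{i\in I}\big(1+\bar\lambda_i\,df_i\wedge\vartheta_i\big)\,e^{-f_i\bar\lambda_i(\lambda_i+e_i)}.$$
Smooth forms have negligible components along $d\log w_i$ for $i\in I$. So only the term containing every $df_i\wedge\vartheta_i$ matters. For that term, the region where $\kappa\ne1$ has negligible volume.

Integrate over the normal discs, on which $f_i$ increases outwards from $1/L$ to $L$. Up to a negligible error, the contribution is
$$\int_{Z\cap\bigcap_{i\in I}E_i}\beta\,\prod_{i\in I}\mathbf e(a_i\lambda_{i2}z)\,\frac{e^{-\bar\lambda_i(\lambda_i+e_i)/L}}{\lambda_i+e_i}.$$
When $\chi_i=0$, intersecting with $E_i$ is multiplication by $e_i$. Summing over all $\lambda$ and using (1) gives $\Theta(A)$ in the limit. ∎

## 4. Poisson summation and the proof of Theorem B

In $J(Q_0)$, integrate first along the fibres of $\mathcal I_v\to S_v$. The factors coming from $S$ are the same for $A$ and $A'$.

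Fix a flat volume element on $V_1$. Let $\mu_\Lambda$ be the image of the volume on a fibre of $\mathcal I_v$ under the map $(P_1,P_2)$ to $V_1^2$. Put $N=N_{v_1}-\tau N_{v_2}$, and write $\psi=du$ for the odd fibre variables. Since $dP=N\psi$, the fibre integral is $\int F\,d\mu_\Lambda$, where $F$ is the Berezin integral
$$F(P)=\int d\psi\ \exp\big(-\bar P^TGP+\bar P^TdG\,\psi+(\bar N\psi)^TG\psi\big).$$

For $A'$ the data are $\Lambda^\vee$, $\gamma_k'=(\gamma_k^T)^{-1}$, $N'=-N^T$, and the dual volume element. Put
$$[P,P']=\langle P_1,P_2'\rangle-\langle P_2,P_1'\rangle,\qquad \hat F(P')=\int F(P)\,\mathbf e([P,P'])\,dP_1\,dP_2 .$$

**Lemma 2.** *For every Schwartz function $F$ on $V_1^2$, we have $\int F\,d\mu_\Lambda=\int\hat F\,d\mu_{\Lambda^\vee}$.*

*Proof.* Consider the complex $V\to V^2\to V$ with
$$d_0u=\big((\gamma_1-1)u,(\gamma_2-1)u\big),\qquad d_1\delta=(\gamma_1-1)\delta_2-(\gamma_2-1)\delta_1,$$
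and its analogue for $V^*$. The pairing
$$(\delta,\delta')=\langle\gamma_2\delta_1,\delta_2'\rangle-\langle\gamma_1\delta_2,\delta_1'\rangle$$
is perfect on $\Lambda^2\times(\Lambda^\vee)^2$. It satisfies
$$(\delta,d_0u')=\langle d_1\delta,u'\rangle,\qquad(d_0u,\delta')=-\langle\gamma_1\gamma_2u,d_1\delta'\rangle .$$

Give $\Lambda$ covolume 1, and define a measure on $V^2$ by
$$M_\Lambda(H)=\int_{V/\Lambda}\ \sum_{n\in\Lambda^2,\ d_1n=0}H(n+d_0u)\,du .$$
Impose the condition $d_1n=0$ by integrating $\mathbf e((n+d_0u,d_0u'))$ over $u'\in V^*/\Lambda^\vee$. Then apply Poisson summation in $n$, with dual variable $n'$. The integral over $u$ now imposes $d_1n'=0$. Thus $M_\Lambda$ and $M_{\Lambda^\vee}$ are Fourier transforms of each other for the pairing $(\ ,\ )$.

The complex is exact on $V_2$. So $M_\Lambda$ is the product of $\mu_\Lambda$, written in the variables $\delta$, with the measure $(d_0)_*du$ on $V_2^2$. The latter equals the Dirac measure of the equation $d_1\delta=0$. To see this, split $V_2$ into summands on which some $\gamma_k-1$ is invertible. On such a summand both measures are $|\det(\gamma_k-1)|^{-1}d\delta_k$ on $\ker d_1$. Hence the $V_2$-factors are Fourier dual, and therefore so are the $V_1$-factors.

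On $V_1$, the substitution $\delta\mapsto P$ has determinant 1, and
$$(\delta,\delta')=[UP,P'],\qquad U=1+\tfrac12(N_{v_1}+N_{v_2}).$$
On the support of $\mu_\Lambda$ we have $N_{v_1}P_2=N_{v_2}P_1$. So $U$ is induced by the volume-preserving map $u\mapsto u+\frac12(P_1+P_2)$ of the fibre of $\mathcal I_v$. Thus $U$ preserves $\mu_\Lambda$, and the lemma follows. ∎

Put $c=\pi/\operatorname{Im}\tau$, so that $\mathbf e([P,P'])=\exp(c\bar P'^TP-c\bar P^TP')$. Regard $G$ as a metric on $V_1$. Gaussian integration gives
$$\hat F(P')=\frac{c^{\dim V_1}}{\det G}\int d\psi\,\exp\big(-c^2\bar P'^TG^{-1}P'+c\,\bar P'^TG^{-1}dG\,\psi+(\bar N\psi)^TG\psi\big).$$
Substitute $G'=c^2G^{-1}$ and $\psi'=-G\psi/c$. Since $\dim V_1$ is even, the Berezinian cancels the prefactor:
$$\hat F(P')=\int d\psi'\,\exp\big(-\bar P'^TG'P'+\bar P'^TdG'\,\psi'+(\bar N'\psi')^TG'\psi'\big).$$

This is the function $F$ for $A'$ with the metric $G'$. On all of $V^*$, the metric $c^2G^{-1}$ is a multiple of the Hodge metric of $A'$. Inversion commutes with restriction to $V_1$ up to a negligible error, because the $\sigma_k$ preserve $G$ up to a negligible error.

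So the integrals $J(Q_0)$ for $A$ and $A'$ differ negligibly. Proposition 1 gives (3), and **Theorem B is proved**. ∎

Put $\theta_p(x)=(x;p)_\infty(p/x;p)_\infty$. For a virtual character $T=\sum_{j\neq0}m_j\zeta^j$ of $\mathbb C^*$, put
$$\mathcal E(T)=\prod_j\big(\theta_p(y\zeta^j)/\theta_p(\zeta^j)\big)^{m_j}.$$

**Corollary 3.** *In Theorem B, suppose that $K_X,K_{X'}$ are torsion, and that $B$ is a representation of $\mathbb C^*$ with positive weights. Suppose the action lifts to $X$ and $X'$ with finitely many fixed points. Then*
$$\sum_{x\in X^{\mathbb C^*}}\mathcal E(T_x^*X)=\sum_{x\in X'^{\,\mathbb C^*}}\mathcal E(T_x^*X').$$

*Proof.* The units on $X$ are constant, so a power of $K_X$ is equivariantly a character. The same holds for $X'$. Theorem B therefore applies to the Borel constructions over $\mathbb P^k$, for every $k$. Cancelling the invertible class $\mathcal Ell(\mathbb P^k)$ gives equality of the equivariant pushforwards. Now apply localization, with $p=\mathbf e(\tau)$ and $y=\mathbf e(z)$, and continue analytically in $\zeta$. ∎

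## 5. Two Hitchin systems

The auxiliary notation of Sections 2–4 is no longer in force. Let $n\ge2$ and $h=2n$, and let $m>h$ be prime to $h$. Let $R$ be $C_n$ or $B_n$, with Lie algebra $\mathfrak g$, and put $\epsilon=0$ or $1$ respectively.

Let $\rho$ be the half-sum of the positive coroots, so that $\alpha(\rho)$ is the height of $\alpha$. The multiset of heights is the same for $B_n$ and $C_n$. Let $\mathcal A_m$ be the set of dominant coweights $\lambda$ with $\alpha_{\max}(\lambda)\le m$. Put
$$\chi(x)=n+\sum_{\alpha\in R}x^\alpha,\qquad q=\zeta^h,\qquad t=\zeta^{-m},\qquad x_\lambda=t^\rho q^\lambda .$$

Give variables $w,y$ the degrees $h,m$. Let $\mathcal B$ be the affine space of polynomials $f=y^h-w^m+(\text{terms of lower degree})$ that are even in $y$. The grading makes $\mathbb C^*$ act on $\mathcal B$ with positive weights.

The spaces below are versions of those in [OY] and [BBMY]. The duality of their generic fibres goes back to Hitchin [H].

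**Proposition 4.** *There are smooth connected varieties $X_R\to\mathcal B$, for $R=B_n,C_n$, satisfying the hypotheses of Corollary 3. There is a two-to-one surjection $\mathcal A_m\to X_R^{\mathbb C^*}$, and the cotangent character at the image of $\lambda$ is*

$$T_\lambda^*=\Xi-\frac{1-t}{1-q}\,\chi(x_\lambda),\tag{6}$$

*where $\Xi\in\mathbb Q(\zeta)$ depends neither on $\lambda$ nor on the type.*

*Proof.* **Construction.** Let $\mathbb P$ be the projective $w$-line with an orbifold point of order $h$ at infinity. A vector bundle on $\mathbb P$ is a free $\mathbb C[w]$-module $E$, filtered by assigning degrees $d_i$ to a basis. We take rank $h+\epsilon$ and $\sum d_i=0$. In type $B$ the $d_i$ are integers. In type $C$ we shift them into $\frac12+\mathbb Z$.

A Higgs field is an endomorphism $\varphi$ raising degrees by at most $m$, whose characteristic polynomial has leading part $y^\epsilon(y^h-w^m)$. Then $E_\infty=(\operatorname{gr}E)[w^{-1}]$ is a graded module over
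$$\mathbb C[w^{\pm1},y]/\big(y^\epsilon(y^h-w^m)\big)=\mathbb C[u^{\pm1}]\times\mathbb C[w^{\pm1}]^{\epsilon},\qquad\deg u=1,$$
of rank one on each factor.

A proper nonzero $\varphi$-invariant subbundle can exist only in type $B$, where at infinity it must be one of the two summands. Its sum of degrees is then $\equiv n\pmod h$, hence nonzero. So semistable pairs are stable.

Moduli spaces of semistable twisted parabolic Higgs bundles are projective over the space of characteristic polynomials [Y]. Our stable pairs form a closed subscheme of such a space. Let $X_R$ be its fixed scheme under $(E,\varphi)\mapsto(E^*,-\varphi^T)$. It is projective over $\mathcal B$.

A point of $X_R$ carries a perfect bilinear form, unique up to scale, for which $\varphi$ is skew-adjoint. In type $B$ the form is symmetric, since the rank is odd. In type $C$ it is skew, since $u$ is skew-adjoint and $\langle u^{-1}e,e\rangle\ne0$ for nonzero $e\in E_\infty$ of degree $\frac12$.

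Conversely, every such self-dual pair is stable. The only possible invariant subbundles are $\ker\varphi$ and its orthogonal. They have equal degrees and their direct sum injects into $E$.

**Smoothness and canonical bundle.** Let $\mathfrak g_{<k}$ be the sheaf of skew-adjoint endomorphisms of degree $<k$. The object $E_\infty$, with its form and Higgs field, is rigid and has finite automorphism group. So deformations are governed by the complex
$$\operatorname{ad}\varphi:\ \mathfrak g_{<0}\to\mathfrak g_{<m}.$$

Both $\mathbb H^0$ and the Serre dual of $\mathbb H^2$ consist of endomorphisms of negative degree commuting with $\varphi$. These are nilpotent, while $\varphi$ is generically regular semisimple, so they vanish. Hence $X_R$ is smooth, with tangent space $R\Gamma(\mathfrak g_{<m})-R\Gamma(\mathfrak g_{<0})$ in K-theory.

This class is a sum of graded pieces of the adjoint of $E_\infty$. Those bundles have finite structure group, so $K_{X_R}$ is torsion.

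**Fixed points.** At a fixed point, $E$ is graded with $\varphi$ homogeneous of degree $m$. Normalize the grading so that the form has degree 0. This grading induces the filtration, since the difference of the two gradings on $E_\infty$ is skew-adjoint and scalar on each summand.

Choose a homogeneous hyperbolic basis with degrees $\pm d_1,\dots,\pm d_n$, and $0$ in type $B$. Their residues modulo $h$ are prescribed by $E_\infty$. After acting by $W$, we therefore have $d=m\rho-h\lambda$ for a coweight $\lambda$. Only roots of height $\equiv1\pmod h$ can occur in $\varphi$, so
$$\varphi=\sum_{i=1}^nc_i\,e_{\alpha_i}w^{\alpha_i(\lambda)}+c_0\,e_{-\alpha_{\max}}w^{m-\alpha_{\max}(\lambda)} .$$

All $c_i$ are nonzero, as $\varphi$ is not nilpotent. Hence $\lambda\in\mathcal A_m$. The torus scales $c_1,\dots,c_n$ to 1, and the characteristic polynomial then determines $c_0$. So each $\lambda\in\mathcal A_m$ gives exactly one fixed point.

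Two coweights give the same point exactly when their vectors $d$ are $W$-conjugate. These vectors are regular, and the stabilizer of $m\rho$ modulo $h$ times the coweight lattice has order two. It is generated by $d_1\mapsto-d_1$ in type $B$, and by $d_i\mapsto-d_{n+1-i}$ in type $C$. So the map is two-to-one.

**Weights.** An element of degree $j$ has tangent weight $m-j$ in $\mathfrak g_{<m}$ and $-j$ in $\mathfrak g_{<0}$. Let $[j]_k$ be the least integer $\ge k$ congruent to $j$ modulo $h$. Summing over the weights $\alpha$ of $\mathfrak g$, with $j=\alpha(d)$, we get
$$T^*_\lambda=\sum_\alpha\frac{t\,(\zeta^j-\zeta^{[j]_m})-(\zeta^j-\zeta^{[j]_0})}{1-q}.$$
Since $\zeta^{-d}=x_\lambda$ and $j\equiv m\,\alpha(\rho)\pmod h$, this proves (6).

**Connectedness.** By Białynicki-Birula, every component contains a fixed point whose tangent weights are all positive. The number of nonpositive weights is
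$$h^1(\mathfrak g_{<0})-h^1(\mathfrak g_{<m})=\#\{(\alpha,k):k\ge1,\ 0\le\alpha(d)-hk<m\}.$$
As $m>h$, this vanishes only if $\alpha(d)<h$ for all roots $\alpha$. Given the residues of the $d_i$, this forces $d\in W\rho$. So there is exactly one such fixed point, and $X_R$ is connected.

**Generic fibres.** The Kostant section, on the bundle with $d=m\rho$, is a section of $X_R\to\mathcal B$. For generic $f$, let $C$ be the smooth completion of $\{f=0\}$. The involution $\sigma:y\mapsto-y$ fixes $m$ finite points $o_1,\dots,o_m$ and the unique point $\infty$. Put $C'=C/\sigma$.

In type $C$, the spectral correspondence identifies the fibre with the Prym variety $\operatorname{Prym}=\{L:\sigma^*L\cong L^{-1}\}$. It is connected, and its dual is $J(C)/J(C')$.

In type $B$, the spectral curve is $C\cup\mathbb P$, with nodes at the $o_i$. Near a node, the $\mathfrak{so}_3$-block of $\varphi$ has quadratic invariant with a simple zero. So the block is nonzero, hence regular, and the spectral sheaf is a line bundle. The fibre is therefore the group $\mathcal P$ of line bundles on $C\cup\mathbb P$ with $\sigma^*L\cong L^{-1}$. Such a bundle is trivial on $\mathbb P$. The kernel of the restriction $\mathcal P\to\operatorname{Prym}$ is the group $\{\pm1\}^m/\pm1$ of gluing signs.

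Define $J(C)\to\mathcal P$ by $F\mapsto F\otimes\sigma^*F^{-1}$, with its canonical trivializations at the $o_i$. This map is surjective, because it covers $\operatorname{Prym}$ and sends $\mathcal O(o_i-\infty)$ to the sign change at $o_i$.

Its kernel consists of the degree-zero bundles with a $\sigma$-linearization that is trivial at every $o_i$. By parity of the degree, the linearization is also trivial at $\infty$. So the kernel is $J(C')$. Hence $\mathcal P=J(C)/J(C')$ is dual to $\operatorname{Prym}$. All these maps are defined over $\mathbb C(\mathcal B)$. ∎

## 6. Proof of Theorem A

The index is multiplicative over irreducible components and is unchanged by linear isomorphisms of root systems. So it suffices to compare $B_n$ and $C_n$ for $n\ge2$.

**Expansion.** Let $q$ and $t=s_3$ be independent again. Let $\operatorname{Exp}$ be the plethystic exponential, which turns sums into products and sends a monomial $x$ to $(1-x)^{-1}$. Let $\langle\,\cdot\,\rangle_R$ be the average against the Macdonald weight $\prod_{\alpha\in R}(x^\alpha;q)_\infty/(tx^\alpha;q)_\infty$, normalized by $\langle1\rangle_R=1$. The definition of $I_R$ reads
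$$I_R=c_R\,\langle F\rangle_R,\qquad F=\operatorname{Exp}\Big[\frac{1-t}{1-q}\Big(1-\frac{(1-s_1)(1-s_2)}{1-p}\Big)\chi(x)\Big].$$
By Macdonald's constant term identity (see [SV, (14)]), for both types
$$c_R=\prod_{j=1}^n\frac{(qt^{2j-1};q)_\infty}{(t^{2j};q)_\infty}.$$

Put $p=\varepsilon^2$, $s_1=\varepsilon b$ and $s_2=\varepsilon q/(bt)$. Then $F=\sum_kF_k\varepsilon^k$, where $F_0=1$ and each $F_k$ is a $W$-invariant Laurent polynomial in the $x^\alpha$ over $\mathbb C(q,t)[b^{\pm1}]$. We must show that $\langle F_k\rangle_R$ is independent of the type.

The next lemma is a form of the discrete orthogonality of Macdonald polynomials (compare [DE]). Put $w_\lambda=\operatorname{Exp}[T^*_\lambda]\in\mathbb C(\zeta)$.

**Lemma 5.** *Let $H$ be a $W$-invariant Laurent polynomial in the $x^\alpha$ over $\mathbb C(q,t)$. Then $\langle H\rangle_R\in\mathbb C(q,t)$, and for all large $m$ prime to $h$,*
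$$\langle H\rangle_R\Big|_{q=\zeta^h,\ t=\zeta^{-m}}=\frac{\sum_{\lambda\in\mathcal A_m}w_\lambda H(x_\lambda)}{\sum_{\lambda\in\mathcal A_m}w_\lambda}.$$

*Proof.* Let $\nu$ run over the $W$-orbit of the minuscule coweight; this orbit is stable under $\nu\mapsto-\nu$. Put
$$A_\nu(x)=\prod_{\alpha(\nu)=1}\frac{1-tx^\alpha}{1-x^\alpha},\qquad \mathcal DH(x)=\sum_\nu A_\nu(x)\big(H(q^\nu x)-H(x)\big).$$
By [M, §5], $\mathcal D$ is self-adjoint for the Macdonald weight and triangular on orbit sums. Its diagonal entries are nonzero in $\mathbb C(q,t)$, except on the constants. Hence $H=\langle H\rangle_R+\mathcal DH_1$ over $\mathbb C(q,t)$. For large $m$, the finitely many denominators involved do not vanish under the specialization.

We now show that $\sum_\lambda w_\lambda\,\mathcal DH_1(x_\lambda)=0$. No $x_\lambda^\alpha$ equals 1, since no height is divisible by $h$. The equation $tx_\lambda^\alpha=1$ holds in exactly two cases:

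- $-\alpha$ is simple and $\alpha(\lambda)=0$;
- $\alpha=\alpha_{\max}$ and $\alpha(\lambda)=m$.

Thus $A_\nu(x_\lambda)=0$ exactly when $\lambda+\nu\notin\mathcal A_m$. If $\lambda+\nu\in\mathcal A_m$, then (6) gives
$$T^*_{\lambda+\nu}-T^*_\lambda=(1-t)\sum_{\alpha(\nu)=1}\big(x_\lambda^\alpha-x_{\lambda+\nu}^{-\alpha}\big).$$
This says $w_\lambda A_\nu(x_\lambda)=w_{\lambda+\nu}A_{-\nu}(x_{\lambda+\nu})$, so the terms cancel in pairs.

Finally, $\sum w_\lambda\ne0$. As $\zeta\to\infty$ it tends to 2, because exactly one fixed point has all tangent weights positive. ∎

**Identification with the elliptic genus.** Specialize $q=\zeta^h$ and $t=\zeta^{-m}$, and put $U=T^*_\lambda-T^*_0$. By (6), its dual character is $\bar U=(q/t)U$. Since $s_1s_2=pq/t$,
$$\frac{w_\lambda F(x_\lambda)}{w_0F(x_0)}=\operatorname{Exp}\Big[\frac{(1-s_1)(1-s_2)}{1-p}\,U\Big]=\operatorname{Exp}\Big[\frac{(1-s_1)U+p(1-s_1^{-1})\bar U}{1-p}\Big]=\frac{\mathcal E(T_\lambda^*)}{\mathcal E(T_0^*)},$$
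where $\mathcal E$ is evaluated at $y=s_1$.

The quantities $\chi(x_0)$, $T_0^*$, $w_0$ and $F(x_0)$ are the same for both types. By Proposition 4 and Corollary 3, so is $\sum_\lambda\mathcal E(T^*_\lambda)$. Hence the power series $\sum_\lambda w_\lambda F(x_\lambda)$ in $\varepsilon$ is independent of the type. So is its constant term $\sum_\lambda w_\lambda$.

By Lemma 5, for each $k$ the rational function $\langle F_k\rangle_{B_n}-\langle F_k\rangle_{C_n}$ vanishes on the curves $q^mt^h=1$ for all large $m$ prime to $h$. These are infinitely many distinct irreducible curves, so the function is zero.

Thus $I_{B_n}=I_{C_n}$ for $0<q,t<1$, $b\ne0$ and small $\varepsilon$. Both sides are holomorphic on the connected parameter domain, so they agree everywhere. ∎
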